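# Hopf algebras of upper motives and the complete motivic decomposition in inner type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every projective homogeneous variety $X$ of inner type we attach a finite group scheme over $\mathbb F_p$. The multiplicities of the upper motive of $X$ in motives of projective homogeneous varieties are multiplicities of the regular representation of this group scheme. This extends the theory of the $J$-invariant beyond generically split varieties. We compute the group scheme for all semisimple groups of inner type A, and obtain the complete mod $p$ motivic decomposition and the canonical $p$-dimension of all their projective homogeneous varieties. In particular, we prove the motivic rigidity conjecture for generalized Severi–Brauer varieties.

## 1. Introduction

Fix a prime $p$ and an arbitrary field $F$. Chow groups $\mathrm{Ch}$ and Chow motives have coefficients in $\mathbb F_p$. A *flag variety* is a projective homogeneous variety under some semisimple group of inner type. Products of flag varieties are flag varieties. A *motive* will mean a finite sum of shifts of summands of motives of flag varieties.

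The *upper motive* $U(X)$ is the indecomposable summand of $M(X)$ with $\mathrm{Ch}^0\ne0$. For a central simple algebra $A$, we write $X_d(A)$ for the variety of right ideals of reduced dimension $d$, and $\operatorname{ind}_pA$ for the $p$-part of the index.

### Previous results

Calmès, Petrov, Semenov and Zainoulline [CPSZ] reduced the motives of many flag varieties of type A to those of the $X_d(A)$, and posed the problem of decomposing the latter. With field coefficients they solved it for $d$ prime to $\operatorname{ind}A$. They also showed that integral decompositions are not unique. The main later results are these.

* For *generically split* $X$, Petrov, Semenov and Zainoulline [PSZ] described $U(X)$ and the canonical $p$-dimension $\operatorname{cd}_pX$ by the $J$-invariant. Petrov and Semenov [PS] interpreted this invariant as a Hopf algebra, and used it to detect the upper motive of the variety of Borel subgroups in other motives.
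* Karpenko [K1] proved that every indecomposable motive is a shift of an upper motive. He pointed out that the multiplicities and shifts remain undetermined, even in type A.
* Karpenko and Merkurjev [KM] computed $\operatorname{cd}_p$ for products of ordinary Severi–Brauer varieties. Karpenko computed it for flag varieties of one algebra [K1], and gave incompressibility criteria for products [K3].
* Let $D$ be a division algebra of degree $p^n$ and $U_m=U(X_{p^m}(D))$. Zhykhovich [Zh] described the multiplicities of $U_0=M(X_1(D))$ and obtained complete decompositions in small cases.

The *rigidity conjecture* ([DC, Conjecture 1]; also [Zh, §1]) states that $U_m$ remains indecomposable over every extension over which $D$ remains division. It was known for $m\le1$ and for $p^m=4$. Both papers ask whether $M(X_{p^m}(D))$ always consists of $U_m$ and shifts of $U_0$, which would imply the conjecture.

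### New results

Let $\operatorname{Num}(Z)$ be $\mathrm{Ch}(Z)$ modulo the kernel of the $\mathbb F_p$-valued intersection pairing, taken over the field of definition of $Z$. This functor extends to motives (§2).

**Theorem A.** *Let $X$ be a flag variety over $F$. Put $K=F(X)$ and $\omega(M)=\operatorname{Num}(M_K)$. Let $R$ be the image of $\mathrm{Ch}(X)$ in $\omega(X)$, and put*
$$H_X=\omega(X)/R^{>0}\omega(X).$$

1. *$H_X$ is a finite-dimensional connected graded Hopf algebra. The group scheme $\Gamma_X=\operatorname{Spec}H_X$ acts on $\omega(M)$, naturally in the $F$-motive $M$.*
2. *$\omega(U(X))$ is the regular representation $H_X$. For every motive $M$, the multiplicity of $U(X)(i)$ in $M$ equals the multiplicity of $H_X(i)$ as a direct summand of the graded representation $\omega(M)$.*
3. *As an algebra, $H_X\simeq\bigotimes_i\mathbb F_p[x_i]/(x_i^{p^{j_i}})$, with $x_i$ homogeneous of some degree $d_i$. The Tate summands of $U(X)_K$ are counted by $\prod_i(1-t^{d_ip^{j_i}})/(1-t^{d_i})$, and*
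$$\operatorname{cd}_pX=\sum_i d_i(p^{j_i}-1).$$

Now let $A_1,\dots,A_r$ be central simple $F$-algebras and $G=\prod_j\mathrm{PGL}_1(A_j)$. For a tuple $q=(q_1,\dots,q_r)$ of powers of $p$ and $c\in\mathbb Z^r$, put
$$A^c=\bigotimes_jA_j^{\otimes c_j},\qquad \mu(c)=\prod_j\frac{q_j}{\gcd(q_j,c_j)},\qquad \rho(c)=\mu(c)\operatorname{ind}_pA^c .$$
Call $q$ *saturated* if $\rho(c)\ge q_j^2$ whenever $p\nmid c_j$. For saturated $q$ put
$$X_q=\prod_jX_{q_j}(A_j),\qquad f_c=\sum_{j:\ p\nmid c_j}c_j\,h_j^{\rho(c)/q_j^2}\in\mathbb F_p[h_1,\dots,h_r],\qquad \deg h_j=q_j^2 .$$

**Theorem B.**

1. *The upper motive of any projective $G$-homogeneous variety $Y$ is $U(X_q)$ for a unique saturated $q$, namely $q_j=\operatorname{ind}_p(A_j)_{F(Y)}$.*
2. *For saturated $q$, the group $\Gamma_{X_q}$ is the subgroup scheme of $\mathbb G_a^r$ defined by the equations $f_c=0$, $c\in\mathbb Z^r$.*
3. *Let $Z$ be a product of varieties of flags of ideals in the $A_j$. A shift of $U(X_q)$ can occur in $M(Z)$ only if, for each $j$, all reduced dimensions in the factors belonging to $A_j$ are divisible by $q_j$. In that case, let $Z'$ be the product of split flag varieties obtained by dividing these dimensions and $\deg A_j$ by $q_j$. On the factors belonging to $A_j$, give the tautological Chern roots $x$ degree $q_j^2$, and let $\Gamma_{X_q}$ act by $x\mapsto x-h_j$. Then the multiplicity of $U(X_q)(i)$ in $M(Z)$ is that of $H_{X_q}(i)$ in $\mathrm{Ch}(Z')$.*
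4. *With $Y$ and $q$ as in (1),*
$$\operatorname{cd}_pY=\min\sum_{i=1}^r\rho(c^{(i)})-\sum_{j=1}^rq_j^2,$$
*where the minimum is over all $c^{(1)},\dots,c^{(r)}\in\mathbb Z^r$ reducing to a basis of $\mathbb F_p^r$.*

Formula (4) specializes to the theorem of [KM] for $q=(1,\dots,1)$, and to the incompressibility theorem of [K1] for $r=1$.

**Theorem C (rigidity).** *Let $E/F$ be a field extension preserving $\operatorname{ind}_pA^c$ for all $c\notin p\mathbb Z^r$. Then every indecomposable summand of the motive of a projective $G$-homogeneous variety remains indecomposable over $E$. In particular, the rigidity conjecture holds.*

For one algebra the answer has a recursive form. Write $[k]_t=(1-t^k)/(1-t)$, and $\binom Nd_t$ for the Gaussian binomial coefficient. Let $P(M)$ be the Poincaré polynomial of $M$ over a splitting field. For $b=\sum b_it^i$, put $b\cdot M=\bigoplus M(i)^{\oplus b_i}$.

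For a power $N$ of $p$, let $B_{N,e}\subset\mathbb F_p[x_1,\dots,x_e]/(x_1^N,\dots,x_e^N)$ be the subalgebra generated by the differences $x_i-x_j$. Put
$$\operatorname{Alt}=\sum_{g\in S_e}\operatorname{sgn}(g)g,\qquad b_{N,e}(t)=t^{-e(e-1)/2}\operatorname{Hilb}\big(\operatorname{Alt}(B_{N,e});t\big).$$

**Theorem D.** *Let $D$ be a division algebra of degree $N=p^n$, and let $1\le d\le N$. The complete motivic decomposition of $X_d(D)$ is*
$$M(X_d(D))\simeq\bigoplus_{p^l\mid d}\ b_{N/p^l,\,d/p^l}\big(t^{p^{2l}}\big)\cdot U_l. \tag{1}$$
*For $n\ge1$,*
$$P(U_1)=[N/p]_{t^{p(p-1)}}\,[N-p+1]_t. \tag{2}$$
*For $p=2$ and $n\ge2$,*
$$P(U_2)=\binom N4_t-[N]_t\,b_{N,4},\qquad b_{N,4}=t^2[N-2]_t\frac{(1-t^{N-2})(1-t^{N-4})}{(1-t^4)(1-t^6)}. \tag{3}$$

Since $b_{N,1}=1$, formula (1) determines every $P(U_m)$ recursively. In general the multiplicities are ranks of explicit matrices over $\mathbb F_p$. Taking Poincaré polynomials in (1) and using (2) and (3) gives closed formulas whenever $p^2\nmid d$, and for $p=2$ whenever $8\nmid d$. We do not obtain closed formulas for all $d$.

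The question of [DC] and [Zh] has a negative answer. For example, if $\deg D=16$, then $M(X_8(D))$ is the sum of $U_3$, of shifts of $U_0$, and of
$$U_1(8)\oplus U_1(12)\oplus U_1(16)\oplus U_1(20)\oplus U_1(24)\oplus U_1(28).$$

The use of the generic point and of coactions follows [PSZ] and [PS]. The graded dimension of $\operatorname{Num}$ records the Tate trace of De Clercq and Quéguiner-Mathieu [DQ]. Numerical Chow groups mod $p$ also underlie Vishik's isotropic motives [V]. The new step is to study the automorphism group of the functor $\omega$, without passing to a splitting field.

## 2. Proof of Theorem A

We use the following known facts.

* **(F1)** Motives satisfy the Krull–Schmidt theorem. An endomorphism of an indecomposable motive is invertible or nilpotent. A nonzero motive remains nonzero over every field extension. See [CM] and [K1, §2].
* **(F2)** Every indecomposable summand of the motive of a product of projective $G$-homogeneous varieties, with $G$ of inner type, is a shift of $U(Y)$ for a projective $G$-homogeneous $Y$. Also, $U(X)\simeq U(Y)$ if and only if each variety has a zero-cycle of degree prime to $p$ over the function field of the other. See [K1, Theorem 3.5 and Corollary 2.15].
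* **(F3)** $\operatorname{cd}_pX=\deg P(U(X))$ [K2, Theorem 5.1].
* **(F4)** $M(X_1(D))$ is indecomposable if $D$ is a division algebra of $p$-power degree [K1, Corollary 2.22].

For a motive $M$, let $\operatorname{Num}^i(M)$ be $\operatorname{Hom}(M,\mathbb F_p(i))$ modulo the morphisms whose composite with every $\mathbb F_p(i)\to M$ is zero. This is an additive contravariant functor extending $\operatorname{Num}(Z)$. By (F1), $\dim\operatorname{Num}^i(M)$ is the multiplicity of $\mathbb F_p(i)$ in $M$. Pull-backs and push-forwards between smooth projective varieties descend to $\operatorname{Num}$.

**Lemma 2.1.** *For flag varieties $Z_1,Z_2$ over any field, the external product $\operatorname{Num}(Z_1)\otimes\operatorname{Num}(Z_2)\to\operatorname{Num}(Z_1\times Z_2)$ is an isomorphism.*

*Proof.* By (F2) we may replace $M(Z_1)$ by some $U(Y)$. If $Y$ has a zero-cycle of degree prime to $p$, then $U(Y)=\mathbb F_p$ and the claim is clear. Otherwise $\operatorname{Num}(Y)$ and $\operatorname{Num}(Y\times Z_2)$ both vanish. ∎

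Put $W=\omega(X)$ and $H=H_X$. Since $X(K)\ne\emptyset$, we have $W^0=\mathbb F_p$. Let $\varepsilon:W\to\mathbb F_p$ be the augmentation. For a flag variety $Z$ over $F$, let $R(Z)$ be the image of $\mathrm{Ch}(Z)$ in $\omega(Z)$. Thus $R(X\times Z)\subset W\otimes\omega(Z)$.

**Lemma 2.2.** *The map $\varepsilon\otimes1:R(X\times Z)\to\omega(Z)$ is surjective. Any lifts $\tilde z_a$ of a basis $z_a$ of $\omega(Z)$ form a $W$-basis of $W\otimes\omega(Z)$ and an $R$-basis of $R(X\times Z)$.*

*Proof.* The augmentation is pull-back to the $K$-point of $X$ given by its generic point. So $\varepsilon\otimes1$ is induced by the restriction $\mathrm{Ch}(X\times Z)\to\mathrm{Ch}(Z_K)$, which is surjective. The lifts form a $W$-basis by Nakayama's lemma.

Consider the $W$-bilinear form $\langle u,v\rangle=(\mathrm{pr}_X)_*(uv)$. On $R(X\times Z)$ it takes values in $R$. The Gram matrix of the $\tilde z_a$ is invertible over $R$, because modulo $R^{>0}$ it is the matrix of the perfect pairing on $\omega(Z)$. If $u=\sum w_a\tilde z_a$ lies in $R(X\times Z)$, then all $\langle u,\tilde z_b\rangle$ lie in $R$. Hence all $w_a$ lie in $R$. ∎

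### The group scheme

Define
$$\delta_Z:\omega(Z)\to H\otimes\omega(Z)$$
by lifting $z$ to $\tilde z\in R(X\times Z)$ and reducing modulo $R^{>0}$. By Lemma 2.2 this does not depend on the lift. It is a graded ring homomorphism. It commutes with every correspondence $\alpha$ over $F$, because $\Delta_X\times\alpha$ carries lifts to lifts. Also $\delta_Z(z)=1\otimes z$ for $z\in R(Z)$.

The homomorphism $(1\otimes\varepsilon)\delta_X:W\to H$ therefore kills $R^{>0}$, and induces an endomorphism $\sigma$ of $H$. If $u\in R(X\times X)$ lifts $w$, then $\sigma(w)$ is the class of $w'=(1\otimes\varepsilon)u$. The transpose of $u$ lifts $w'$. Hence $\sigma^2=\mathrm{id}$.

For a commutative $\mathbb F_p$-algebra $S$, let $\Gamma(S)$ consist of the families $\gamma=(\gamma_Z)$ of $S$-algebra endomorphisms of $S\otimes\omega(Z)$ that commute with all $F$-correspondences of all degrees. Here $Z$ runs over the flag varieties over $F$, including the point. Such a family fixes $R(Z)$ and satisfies $\gamma_{Z_1\times Z_2}=\gamma_{Z_1}\otimes\gamma_{Z_2}$. It preserves the perfect intersection pairings, so it is invertible. Thus $\Gamma(S)$ is a group.

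We claim that
$$\operatorname{Hom}_{\rm alg}(H,S)\to\Gamma(S),\qquad g\mapsto\big((g\otimes1)\delta_Z\big)_Z \tag{4}$$
is bijective. For $\gamma\in\Gamma(S)$, the map $\varepsilon\gamma_X:W\to S$ factors through a homomorphism $\chi(\gamma):H\to S$. Applying $\varepsilon\otimes1$ to $(\gamma_X\otimes\gamma_Z)\tilde z=\tilde z$ gives
$$\gamma_Z\big((\chi(\gamma)\otimes1)\delta_Z(z)\big)=z.$$
So $\gamma^{-1}$ is the image of $\chi(\gamma)$, and (4) is surjective. If $\gamma$ is the image of $g$, then $\chi(\gamma)=g\sigma$. So (4) is injective.

Therefore $H$ is a Hopf algebra representing $\Gamma$, with coactions $\delta_Z$. The gradings of the $\omega(Z)$ give an action of $\mathbb G_m$ on the group $\Gamma$ by conjugation. Since the $\delta_Z$ are graded, this action corresponds to the grading of $H$. Extending to summands and shifts proves part (1).

### Invariants and freeness

Choose $w_1,\dots,w_m\in W$ lifting a basis of $H$. They generate $W$ as an $R$-module, and $R\subset W^\Gamma$.

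They are linearly independent over $W^\Gamma$. Indeed, the elements $\delta_X(w_i)$ form a basis of $H\otimes W$ over $1\otimes W$, since their images $\sigma(w_i)$ under $1\otimes\varepsilon$ form a basis of $H$. A relation $\sum a_iw_i=0$ with $a_i\in W^\Gamma$ gives $\sum(1\otimes a_i)\delta_X(w_i)=0$, so all $a_i=0$. It follows that
$$W^\Gamma=R,\qquad \dim W=\dim W^\Gamma\cdot\dim H. \tag{5}$$

Representations of $\Gamma$ are modules over the dual algebra $H^*$. This algebra is local, because $H$ is connected graded. It is Frobenius, as is every finite-dimensional Hopf algebra. So $H$ is its unique indecomposable injective module, and is free of rank one. The socle of $W$ is $W^\Gamma$, so its injective hull is $H^{\oplus\dim W^\Gamma}$. By (5), $W$ equals this hull. Thus $W$ is a direct sum of shifts of $H$.

The basis $\tilde z_a$ of Lemma 2.2 is invariant, so (5) also gives
$$(W\otimes\omega(Z))^\Gamma=R(X\times Z).$$
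Using the invariant intersection pairings, we obtain:

$(*)$ *Every homogeneous equivariant map $W\to\omega(Z)$ or $\omega(Z)\to W$ is induced by a correspondence over $F$.*

Composing with projectors, the same holds for maps between $\omega(U(X))$ and $\omega(M)$, for any motive $M$.

### Multiplicities and dimension

Put $U=U(X)$. The representation $\omega(U)$ is a summand of $W$, nonzero in degree $0$. By $(*)$ and (F1), its ring of degree-preserving endomorphisms is local. Hence $\omega(U)\simeq H$.

Suppose that $M$ is indecomposable and $H(i)$ is a summand of $\omega(M)$. By $(*)$, the inclusion and projection lift to morphisms $U(i)\to M\to U(i)$ whose composite acts as the identity on $\omega(U(i))$. This composite is not nilpotent, so it is invertible, and $M\simeq U(i)$. The Krull–Schmidt theorem on both sides now proves part (2).

The algebra structure in part (3) is Borel's theorem [MM, Theorem 7.11], applied after doubling degrees. The count of Tate summands follows from $\omega(U)\simeq H$.

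Let $d=\sum d_i(p^{j_i}-1)$ be the top degree of $H$. Write $U=(X,\pi)$ and put $U'=(X,\pi^t)$. The motive $U'$ is indecomposable, and the intersection pairing makes $\omega(U')$ dual to $\omega(U)$. So $\omega(U')\simeq H(\dim X-d)$, and part (2) gives $U'\simeq U(\dim X-d)$. Since $\deg P(U')=\dim X$, we get $\deg P(U)=d$. Now apply (F3). ∎

## 3. Numerical Chow rings in type A

Let $C$ be a central division algebra over a field $K$, of degree $q$, a power of $p$. Let $V=C^n$. Right ideals of $\operatorname{End}_C(V)$ correspond to $C$-submodules of $V$.

Let $Z$ be the variety of flags of submodules with successive quotients of reduced dimensions $m_1,\dots,m_k$, where $\sum m_i=qn$. Let $\mathcal S_i$ be the tautological successive quotients. They are vector bundles of ranks $qm_i$.

**Lemma 3.1.** *If some $m_i$ is not divisible by $q$, then $\operatorname{Num}(Z)=0$. Otherwise write $m_i=qe_i$, and let $Z'$ be the variety of flags in $K^n$ with successive quotients $S_i$ of ranks $e_i$. There is a ring isomorphism, multiplying degrees by $q^2$,*
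$$\varphi:\mathrm{Ch}(Z')\to\operatorname{Num}(Z),\qquad c_a(S_i)\mapsto c_{q^2a}(\mathcal S_i).$$
*Any field extension over which $C$ remains division induces an isomorphism on $\operatorname{Num}(Z)$.*

*Proof.* Let $\mathbb G_m$ act on the $n$ summands of $C^n$ with distinct weights. By the motivic Białynicki-Birula decomposition [Br, §3], $M(Z)$ is the sum of the motives of the fixed components, each shifted by the rank of the positive part of its normal bundle.

Each component is a product of varieties of flags of submodules of $C$. It has a zero-cycle of degree prime to $p$ only if all these submodules are $0$ or $C$, that is, only if it is a coordinate flag. This proves the first assertion. It also proves the last one: over both fields, the numerically trivial classes are exactly those coming from the other components.

At a coordinate flag, the tangent weights are those at the corresponding point of $Z'$, each repeated $q^2$ times. Hence $\operatorname{Num}(Z)$ has the graded dimension of $\mathrm{Ch}(Z')$, with degrees multiplied by $q^2$. In particular it vanishes in degrees not divisible by $q^2$. The ring $\mathrm{Ch}(Z')$ is generated by the $c_a(S_i)$ subject to $\prod c(S_i)=1$, so Whitney's formula shows that $\varphi$ is well defined.

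The point class of $Z'$ is $\prod_ic_{\rm top}(S_i^\vee)^{e_{i+1}+\dots+e_k}$. Its image is the same expression in the $\mathcal S_i^\vee$. We check that this is the class of a rational point.

Fix a coordinate flag $(V_i)$. The reduced trace identifies $\mathcal Hom_C(\mathcal S_1,V/V_1)$ with $(\mathcal S_1^\vee)^{\oplus(n-e_1)}$. The zero scheme of the tautological section of this bundle is the variety of the remaining flags in $V/V_1$, and has the expected codimension. Induction on $k$ gives the claim.

Every nonzero ideal of $\mathrm{Ch}(Z')$ contains the point class. So $\varphi$ is injective, and it is bijective by the dimension count. ∎

To compute in these rings, we use the morphism
$$\iota:Z'\to Z,\qquad (V'_i)\mapsto(V'_i\otimes_KC).$$
Since $\iota^*\mathcal S_i=S_i^{\oplus q^2}$, we have
$$\iota^*\varphi(x)=x^{q^2}. \tag{6}$$
The Chow ring of $\mathrm{Gr}(e,n)$ agrees with a polynomial ring up to any given degree when $n$ is large. Hence, for a product of Grassmannians of submodules of fixed reduced dimensions, $\iota^*$ is injective on $\operatorname{Num}$ in any given degree once the ambient modules are large.

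We can always enlarge the ambient modules. For an $F$-algebra $A$, the inclusion $A\subset A^m$ of right modules gives an $F$-embedding $X_d(A)\subset X_d(M_m(A))$ compatible with tautological bundles.

Now let $A_1,\dots,A_r$ be central simple $F$-algebras. Let $K/F$ be any extension such that $\operatorname{ind}(A_j)_K=q_j$ is a power of $p$ for each $j$. Put $X=\prod X_{q_j}(A_j)$ and $n_j=\deg A_j/q_j$. Lemmas 2.1 and 3.1 give
$$\operatorname{Num}(X_K)=\mathbb F_p[h_1,\dots,h_r]/(h_1^{n_1},\dots,h_r^{n_r}),$$
where $h_j=\varphi(c_1(\mathcal O(-1)))$ on the $j$-th factor. Call a numerical class *$F$-rational* if it comes from the Chow group over $F$.

**Lemma 3.2.**

(a) *Let $Z$ be a variety of flags of ideals in $A_j$, with all reduced dimensions divisible by $q_j$. Let $x_1,\dots,x_e$ be the Chern roots of a tautological subbundle on $Z'$. Then the elementary symmetric polynomials in $x_1-h_j,\dots,x_e-h_j$ are $F$-rational in $\operatorname{Num}((X\times Z)_K)$.*

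(b) *For $c\in\mathbb Z^r$, we have $\rho(c)\ge q_j^2$ whenever $p\nmid c_j$, and $f_c\in\operatorname{Num}(X_K)$ is $F$-rational. Here $\rho$ is computed over $F$.*

*Proof.* (a) Drop the index $j$. By pull-back we may assume that $X=X_q(A)$ and $Z=X_{qe}(A)$. By restriction we may assume that the ambient modules are large.

Let $\mathcal I,\mathcal I'$ be the tautological ideals on the two factors. The vector bundle $\mathcal E=\mathcal Hom_A(\mathcal I,\mathcal I')$ is defined over $F$. On $\mathbb P^{n-1}\times\mathrm{Gr}(e,n)$ we have $\iota^*\mathcal E=\mathcal Hom(\mathcal O(-1),S)^{\oplus q^2}$, where $S$ is the tautological subbundle. By (6) and the injectivity of $\iota^*$, the numerical class of $c_{q^2a}(\mathcal E)$ is the $a$-th elementary symmetric polynomial in the $x_i-h$.

(b) Put $\rho=\rho(c)$. We may assume that all $n_j>\rho$. Write $c_j=a_jq_j+b_j$ with $0\le b_j<q_j$. Over a separable closure, $X$ is a product of Grassmannians with tautological bundles $T_j$ of ranks $q_j$. Consider
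$$\bigotimes_j\big(\Lambda^{b_j}T_j\otimes(\det T_j)^{a_j}\big).$$
This bundle is equivariant for the product of the general linear groups, and the centre acts with weight $c$. It therefore descends to a twisted bundle on $X$ of Brauer class $\pm[A^c]$. Tensoring with an oppositely twisted vector space of dimension $\operatorname{ind}A^c$ gives a vector bundle $\mathcal E_c$ on $X$ over $F$.

The $p$-part of $\binom{q_j}{b_j}$ is $q_j/\gcd(q_j,c_j)$. So $\mathcal E_c$ has rank $u\rho$ with $p\nmid u$.

Put $z_j=c_1(\mathcal O_j(-1))$ on $\prod\mathbb P^{n_j-1}$. Geometrically, $\iota^*T_j=\mathcal O_j(-1)^{\oplus q_j}$. Thus $\iota^*\mathcal E_c$ is geometrically a sum of $u\rho$ copies of $\bigotimes\mathcal O_j(-c_j)$, and
$$\iota^*c_\rho(\mathcal E_c)=\binom{u\rho}{\rho}\Big(\sum_jc_jz_j\Big)^{\rho}=u\sum_jc_jz_j^{\rho}.$$
The map $\iota^*$ sends $h_j$ to $z_j^{q_j^2}$ and is injective in degree $\rho$. Hence $q_j^2\mid\rho$ whenever $p\nmid c_j$, and the numerical class of $c_\rho(\mathcal E_c)$ is $uf_c$. ∎

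## 4. Proofs of Theorems B and C

Recall that a variety of flags of ideals has a rational point if and only if the index divides all its reduced dimensions. We also use the index reduction formula for generalized Severi–Brauer varieties [MPW]. Applied to one factor at a time, it gives, for powers $q_j\mid\deg A_j$ of $p$ and any central simple $F$-algebra $B$,
$$\operatorname{ind}_pB_{F(X_q)}=\min_{c\in\mathbb Z^r}\ \mu(c)\operatorname{ind}_p(B\otimes A^c). \tag{7}$$

### Proof of B(1)

We first show that $q$ is saturated if and only if $\operatorname{ind}(A_j)_{F(X_q)}=q_j$ for all $j$. The "if" part is in Lemma 3.2(b).

Conversely, let $q$ be saturated, and let $\mathbf e_j$ be the standard basis vectors. Taking $c=\mathbf e_j$ shows that $q_j\mid\operatorname{ind}A_j$. The index of $A_j$ over $F(X_q)$ divides $q_j$. Apply (7) with $B=A_j$. If $p\nmid c_j$, the corresponding term is at least $\mu(c)\ge q_j$. If $p\mid c_j$, it is at least $\rho(c+\mathbf e_j)/q_j\ge q_j$. So the index equals $q_j$.

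Given $Y$, put $q_j=\operatorname{ind}_p(A_j)_{F(Y)}$. Then $q_j$ divides the reduced dimensions in the $j$-th factor of $Y$, so $Y$ has a point over $F(X_q)$. Also, $X_q$ has a point over an extension of $F(Y)$ of degree prime to $p$. By (F2), $U(Y)\simeq U(X_q)$.

Over that extension $X_q$ is a rational variety, so $\operatorname{ind}_p(A_j)_{F(Y\times X_q)}=q_j$. Hence the index over the subfield $F(X_q)$, which divides $q_j$, equals $q_j$. Thus $q$ is saturated.

Finally, if $q,q'$ are saturated and $U(X_q)\simeq U(X_{q'})$, then (F2) gives $q_j\mid q'_j$ and $q'_j\mid q_j$. ∎

### Proof of B(2)

Put $X=X_q$ and $K=F(X)$. Lemma 3.2(a) provides the lifts that define the coaction. It shows that $\Gamma_X$ acts on the Chern roots belonging to $A_j$ by $x\mapsto x-\bar h_j$, where $\bar h_j$ is the image of $h_j$ in $H_X$.

In particular $\gamma(h_j)=h_j-\bar h_j(\gamma)$, so each $\bar h_j$ is a homomorphism $\Gamma_X\to\mathbb G_a$. These functions generate $H_X$. Hence $\Gamma_X$ is a closed subgroup scheme of $\mathbb G_a^r$. Its ideal $I$ is graded, and contains all $f_c$ by Lemma 3.2(b).

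The ideal $I$ is generated by homogeneous additive polynomials. Indeed, let $\mathfrak g$ be the restricted Lie algebra of additive polynomials. The quotient of $\mathbb F_p[h_1,\dots,h_r]$ by the ideal generated by $\mathfrak g\cap I$ is the restricted enveloping algebra of $\mathfrak g/(\mathfrak g\cap I)$. Its primitive elements are exactly $\mathfrak g/(\mathfrak g\cap I)$. Its map to $H_X$ is injective on primitives, and therefore injective [MM, §§3 and 6].

So let
$$f=\sum_ja_jh_j^{p^s/q_j^2}\in I,$$
where $a_j=0$ if $q_j^2>p^s$. Since $f$ is additive and vanishes on $\Gamma_X$, its class in $\omega(X)$ is invariant. By (5), this class is $F$-rational.

Let $\Phi_s\subset\mathbb F_p^r$ be spanned by the reductions of the $c$ with $\rho(c)\le p^s$. It suffices to show that $a\in\Phi_s$, for then $f$ is a linear combination of the polynomials $f_c^{p^s/\rho(c)}$.

Suppose that $a\notin\Phi_s$. Choose a vector $\lambda$ of positive integers with $\lambda\cdot\Phi_s=0$ and $\lambda\cdot a\ne0$ in $\mathbb F_p$. We derive a contradiction from (F4), applied to an auxiliary algebra.

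*Step 1: an auxiliary algebra.* Put $m=p^{s+1}$. Let $\tau$ permute the variables of $F(y_1,\dots,y_m)$ cyclically, with fixed field $F_0$. Over $F'=F_0((u))$, let $B$ be the cyclic algebra of degree $m$ defined by this extension and by $u$. For every central simple $F$-algebra $A$ and every integer $k$,
$$\operatorname{ind}(A_{F'}\otimes B^{\otimes k})=\operatorname{ind}(A)\cdot\frac m{\gcd(m,k)}. \tag{8}$$
This follows from the formula $\operatorname{ind}(A\otimes(\chi,u))=\operatorname{ord}(\chi)\operatorname{ind}A_{F_0(\chi)}$ for a character $\chi$ over $F_0$ [JW, Theorem 5.15]. In our case $F_0(\chi)$ lies in a purely transcendental extension of $F$, so it preserves $\operatorname{ind}A$.

*Step 2: two field extensions.* Put
$$L=F'\Big(\prod_jX_{q_j}\big(A_j\otimes(B^{\rm op})^{\otimes\lambda_j}\big)\Big).$$
By (7) and (8),
$$\operatorname{ind}B_L=\min_c\ \rho(c)\,\frac m{\gcd(m,1-\lambda\cdot c)}.$$
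For each $c$, either $\rho(c)\ge m$ or $p\mid\lambda\cdot c$. So $B_L$ is a division algebra.

Put $P=X_1(B_L)$ and $K'=L(P)$. Since $K'$ splits $B$, the index of $(A_j)_{K'}$ divides $q_j$. By (7) and (8), it equals
$$\min_{k,c}\ \mu(c)\operatorname{ind}_p\big(A_j\otimes A^c\otimes B^{\otimes(k-\lambda\cdot c)}\big)=\min_c\ \mu(c)\operatorname{ind}_p(A_j\otimes A^c)=q_j .$$
It follows that $A_j\otimes(B^{\rm op})^{\otimes\lambda_j}$ has index exactly $q_j$ over $L$.

*Step 3: rational classes.* We have
$$\operatorname{Num}((P\times X_L)_{K'})=\mathbb F_p[z,h_1,\dots,h_r]/(z^m,h_1^{n_1},\dots,h_r^{n_r}).$$
Apply Lemma 3.2(b) to $K'/L$, the algebras $B,A_1,\dots,A_r$, and the vector $(-\lambda_j,\mathbf e_j)$. The value of $\rho$ on this vector is $q_j^2$. Hence
$$w_j=h_j-\lambda_jz^{q_j^2}$$
is $L$-rational.

The class $f(h)$ is also $L$-rational. Indeed, $K'(X)$ contains $K$ and is purely transcendental over $K'$. By Lemma 3.1, the rings $\operatorname{Num}(X_K)$ and $\operatorname{Num}(X_{K'})$ both map isomorphically to $\operatorname{Num}(X_{K'(X)})$, preserving the $h_j$. So an $F$-cycle representing $f(h)$ over $K$ also represents it over $K'$.

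Consequently
$$f(h)-f(w)=(\lambda\cdot a)\,z^{p^s}$$
is a nonzero $L$-rational class that vanishes on setting $z=0$.

On the other hand, $M(P)$ is indecomposable by (F4). Theorem A for $P$ over $L$ gives $\dim H_P=\dim\operatorname{Num}(P_{K'})$, so $R(P)=\mathbb F_p$. By Lemma 2.2, setting $z=0$ is then injective on the $L$-rational classes of $P\times X_L$. This is a contradiction. ∎

### Proofs of B(3) and B(4)

Part (3) follows from Theorem A(2), Lemmas 2.1 and 3.1, and the description of the action just obtained.

For part (4), choose $c^{(1)},\dots,c^{(r)}$ successively, each with $\rho$ minimal subject to being independent of the preceding ones mod $p$. For every $s$, those with $\rho(c^{(i)})\le p^s$ reduce to a basis of $\Phi_s$. This choice therefore minimizes $\sum\rho(c^{(i)})$, and the $r$ polynomials $f_{c^{(i)}}$ generate $I$.

Since the quotient is finite-dimensional, these polynomials form a regular sequence. Hence
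$$\operatorname{Hilb}(H_X;t)=\frac{\prod_i(1-t^{\rho(c^{(i)})})}{\prod_j(1-t^{q_j^2})}.$$
By Theorem A(3), the degree of this polynomial is $\operatorname{cd}_pX$. By (F3), it is also $\operatorname{cd}_pY$. ∎

### Proof of Theorem C

The saturation condition and the nonzero polynomials $f_c$ involve only vectors $c\notin p\mathbb Z^r$. So the data in Theorem B are the same over $F$ and over $E$. By (F2) and Theorem B, $M(Z)$ and $M(Z_E)$ have the same number of indecomposable summands. Each summand over $F$ stays nonzero over $E$ by (F1). Hence each stays indecomposable.

For $r=1$, the hypothesis says only that $\operatorname{ind}_pA_1$ is preserved. This gives the rigidity conjecture with coefficients in $\mathbb F_p$. The version for arbitrary finite coefficient fields follows, because De Clercq [DC] proved that complete decompositions depend only on the characteristic of the coefficient field. ∎

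## 5. Proof of Theorem D

### The decomposition (1)

The saturated values are $q=p^l$ with $0\le l\le n$. Suppose that $q\mid d$, and put $N'=N/q$ and $e=d/q$. By Theorem B, the Hopf algebra of $U_l$ is $H=\mathbb F_p[h]/(h^{N'})$. Its group scheme acts on $\mathrm{Ch}(\mathrm{Gr}(e,N'))$ by translating the Chern roots. All degrees are multiples of $q^2$, and we divide them by $q^2$.

Let $\partial$ be the operator taking $g(x_1,\dots,x_e)$ to the coefficient of $h^{N'-1}$ in $g(x_1-h,\dots,x_e-h)$. It is the action of a generator of the socle of $H^*$. Its image on $H(i)$ is one-dimensional and lies in degree $i$. It kills every module without free summands, because a vector with $\partial v\ne0$ generates a free, hence injective, submodule. So the multiplicity polynomial is the Hilbert series of the image of $\partial$.

Put $V=\mathbb F_p[x_1,\dots,x_e]/(x_i^{N'})$. By the bialternant formula for Schur polynomials, multiplication by $\prod_{i<j}(x_i-x_j)$ identifies $\mathrm{Ch}(\mathrm{Gr}(e,N'))$ with $\operatorname{Alt}(V)$. This identification commutes with translation and raises degrees by $e(e-1)/2$.

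We have $V=\bigoplus_{i<N'}B_{N',e}\,x_1^i$, so $\partial V=B_{N',e}$. Since $\partial$ commutes with $\operatorname{Alt}$, we get $\partial\operatorname{Alt}(V)=\operatorname{Alt}(B_{N',e})$. This proves (1).

### Formula (2)

For $p=2$, the group $S_2$ acts trivially on $B_{N,2}$. So $b_{N,2}=0$ and $P(U_1)=\binom N2_t$, which is (2).

Let $p$ be odd. Put $B=B_{N,p}$, with homogeneous components $B_j$, and $s=(p-1)/2$. For an $\mathbb F_pS_p$-module $M$ with Brauer character $\chi_M$, put
$$\ell(M)=\frac1{p!}\sum_{g\ p\text{-regular}}\operatorname{sgn}(g)\chi_M(g),\qquad \kappa(M)=\ell(M)-\dim\operatorname{Alt}(M).$$

The permutation module $V=\mathbb F_p[x_1,\dots,x_p]/(x_i^N)$ has a filtration with quotients $B(i)$, $0\le i<N$. The elements of $S_p$ that are not $p$-regular are the $(p-1)!$ cycles of length $p$. Computing the multiplicity of the sign character in the corresponding permutation module in characteristic zero gives
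$$t^{ps}\binom Np_t=\frac1p[N]_{t^p}+[N]_t\sum_j\ell(B_j)t^j .$$
By (1), $P(U_1)=\binom Np_t-[N]_t\,b_{N,p}$. Therefore
$$t^{ps}(1-t)P(U_1)=\frac{1-t}p[N]_{t^p}+(1-t^N)\sum_j\kappa(B_j)t^j. \tag{9}$$

*Reduction to the normalizer.* Let $\Pi=C_p\rtimes C_{p-1}$ be the normalizer of a Sylow $p$-subgroup of $S_p$. Define $\kappa$ for $\Pi$-modules in the same way, with $\Pi$ in place of $S_p$. For both groups $\kappa$ vanishes on projective modules, by lifting to characteristic zero. It is also preserved by induction from $\Pi$ to $S_p$. Since $C_p$ has exactly one fixed point on $S_p/\Pi$, the module $\operatorname{Ind}\operatorname{Res}M$ is the sum of $M$ and a projective module. So $\kappa(M)=\kappa(M|_\Pi)$.

Let $\theta:\Pi\to\mathbb F_p^\times$ be the character describing the conjugation action on $C_p$. Then $\operatorname{sgn}|_\Pi=\theta^s$. The indecomposable $\Pi$-modules are uniserial of length at most $p$, with factors $\theta^a,\theta^{a-1},\dots$ from the socle upwards. Those of length $p$ are projective. The others are killed by $\operatorname{Alt}$, and for them the definition of $\ell$ gives
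$$\kappa(M)=\#\{\text{composition factors }\theta^s\}-\frac{\dim M}p. \tag{10}$$

*The modules $B_j$ up to projectives.* We work in the stable category of $\Pi$-modules, with syzygy functor $\Omega$. Let $Q$ be the span of the differences $x_i-x_j$, and $S=\operatorname{Sym}Q$. For $1\le i<p$, the exact sequence
$$0\to\Lambda^iQ\to\Lambda^i(\mathbb F_p^p)\to\Lambda^{i-1}Q\to0$$
has projective middle term. Hence $\Lambda^iQ\simeq\Omega^i\mathbb F_p$.

We next recall the periodicity of Almkvist and Fossum [AF] in this case. Choose a generator $v$ of $Q$ on which $C_{p-1}$ acts by $\theta$. Then $\Pi$ acts on $\nu=\prod_{g\in C_p}gv\in S_p$ by $\theta$; here and below $S_j$ denotes the degree $j$ part of $S$.

As a ring with $C_p$-action, $S=\mathbb F_p[y_g]/(\sum y_g)$, where $y_g\mapsto gv$. The only fixed monomials in $\mathbb F_p[y_g]$ are the powers of $\prod y_g$. Use the exact sequences $0\to\mathbb F_p[y_g]_{j-1}\to\mathbb F_p[y_g]_j\to S_j\to0$. They show that $S_j$ is projective unless $j\equiv0,1\pmod p$, and that $\nu:\theta\otimes S_j\to S_{j+p}$ is a stable isomorphism for $j\ge0$. Both assertions can be checked on $C_p$. Thus
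$$S_{ap+\epsilon}\simeq\Omega^\epsilon\theta^a\qquad(a\ge0,\ \epsilon\in\{0,1\}).$$

The Koszul complex of the $N$-th powers of the elements of $Q$ resolves $B_j$ by the modules
$$K_i=S_{j-iN}\otimes\Lambda^iQ,\qquad 0\le i<m:=\min(p,\lfloor j/N\rfloor+1).$$
So $B_j$ is projective unless $j=ap+\epsilon$ with $\epsilon\in\{0,1\}$. In that case $\Omega^{-i}K_i\simeq\Omega^\epsilon\theta^{a-i}$, because $N/p\equiv1\pmod{p-1}$.

Let $T_k$ be the complex $K_{k-1}\to\dots\to K_0$, viewed in the stable category. Then $B_j\simeq T_m$. Multiplication by the invariant $\nu^{(p-1)N}$ identifies $T_m$ with the corresponding truncation in a degree $j'>(p-1)N$.

In degree $j'$ all $p$ Koszul terms are present. The triangles $T_k\to T_{k+1}\to\Omega^{-k}K_k$ show that the objects $\Omega^{-\epsilon}T_k$ are represented by modules $0=E_0\subset E_1\subset\dots\subset E_p$ with $E_{k+1}/E_k=\theta^{a-k}$. Since $B_{j'}=0$, the module $E_p$ is projective. It has dimension $p$, so it is uniserial. Hence $E_m$ is uniserial, and $B_j\simeq\Omega^\epsilon E_m$.

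If $m=p$, this gives $\kappa(B_j)=0$. If $m<p$, then (10) gives, with congruences modulo $p-1$,
$$\kappa(B_{ap})=\#\{0\le i<m:\ a-i\equiv s\}-\frac mp,$$
$$\kappa(B_{ap+1})=\#\{1\le i\le p-m:\ a+i\equiv s\}-\frac{p-m}p .$$

Substitute these values into (9). For $N\le j<pN$, replacing $j$ by $j-N$ lowers $m$ by $1$ and lowers $a$ by $1$ modulo $p-1$. The only nonzero coefficients on the right of (9) are then:

* $+1$ at $t^{ap}$, for $a\equiv s$ and $0\le a<(p-1)N/p$;
* $-1$ at $t^{ap+1}$, for $a\equiv s$ and $N/p\le a<N$.

The first progression starts at $a=s$ and the second at $a=N/p+s-1$. Each has $N/p$ terms. So the right side of (9) equals
$$t^{ps}(1-t^{N-p+1})[N/p]_{t^{p(p-1)}},$$
which proves (2).

### Formula (3)

Let $p=2$ and $N=2M\ge4$. Put $w=x_1+x_2+x_3+x_4$, $u=x_1+x_2$ and $v=x_1+x_3$. Then
$$B_{N,4}=\mathbb F_2[w,u,v]/(w^N,u^N,v^N).$$
The normal Klein four-subgroup of the symmetric group acts by $u\mapsto u+w$ and $v\mapsto v+w$. Put $\alpha=u(u+w)$ and $\beta=v(v+w)$. The subgroup $\Sigma$ permuting $x_1,x_2,x_3$ fixes $w$ and acts on $\langle\alpha,\beta\rangle$ as $\mathrm{GL}_2(\mathbb F_2)$. The transposition $\tau=(23)$ exchanges $\alpha$ and $\beta$.

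The elements $\alpha^i\beta^ju^av^b$, with $i,j<M$ and $a,b\le1$, form a basis of $B_{N,4}$ over $\mathbb F_2[w]/(w^N)$. Summing over the Klein group sends $uv$ to $w^2$ and kills $1,u,v$. The image $T$ of this operator is therefore free over $O=\mathbb F_2[w]/(w^{N-2})$, with basis $w^2\alpha^i\beta^j$, $i,j<M$. Moreover,
$$\operatorname{Alt}(B_{N,4})=(1+\tau)\,T^{C_3}.$$

Repeated squaring of $u^2=\alpha+wu$ gives $u^M\in w^{M-1}u+\mathbb F_2[w,\alpha]$. Since $\alpha^M=w^Mu^M$, it follows that $w^2\alpha^M\in wT$, and likewise for $\beta$. Hence $T/wT$ is the $\Sigma$-module
$$\bar T=\mathbb F_2[\alpha,\beta]/(\alpha^M,\beta^M),$$
shifted in degree by $2$.

Since $\tau$ permutes the basis of $T$, the graded $O[\tau]$-module $T$ is a sum of shifts of $O$ and $O[\tau]$. By Krull–Schmidt, so is its summand $T^{C_3}$. Therefore
$$\operatorname{Hilb}(\operatorname{Alt}B_{N,4};t)=t^2[N-2]_t\;g(t^2),$$
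where $g(y)$ is the Hilbert series of $(1+\tau)\bar T^{C_3}$, with $\alpha,\beta$ in degree one.

The trivial $\tau$-summands of $\bar T$ correspond to the monomials $\alpha^i\beta^i$, and are counted by $[M]_{y^2}$. The complement of $\bar T^{C_3}$ is a sum of copies of the two-dimensional simple projective $\Sigma$-module, so it is $\tau$-free. Computing the Hilbert series of $\bar T^{C_3}$ by averaging characters gives
$$g(y)=\frac12\left(\frac13[M]_y^2+\frac23\,\frac{1+y^M+y^{2M}}{1+y+y^2}-[M]_{y^2}\right)=y^3\,\frac{(1-y^{M-1})(1-y^{M-2})}{(1-y^2)(1-y^3)}.$$
Dividing $\operatorname{Hilb}(\operatorname{Alt}B_{N,4};t)$ by $t^6$ gives the stated formula for $b_{N,4}$. The formula for $P(U_2)$ follows from (1), since $b_{N/2,2}=0$. ∎

For example, the formulas give $b_{9,3}=t^2+\dots+t^8$ and $b_{8,4}=t^2+\dots+t^7$. These agree with the decompositions found by Zhykhovich [Zh, §4].
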